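\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cB{\mathcal B}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\def\e{\epsilon}
\def\ty{\tilde y}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Generic flats, multilinear averages and simplices in fractal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha_{k,d}$ be the Hausdorff dimension above which every compact set $E\subset\R^d$ determines a positive measure set of congruence classes of $k$-simplices. We prove that
$$k-1+\frac1k\le\alpha_{k,d}\le k-1+\frac{112}{k}\qquad\text{whenever}\quad \frac{3d+5}{4}\le k\le d.$$
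For $k<d$, the previously known upper bounds were all at least $k$, and the known lower bound in this range was $k-1$. The proof rests on a multilinear projection theorem in which a fixed proportion of the vertices move simultaneously, and on the fact that sufficiently many points of a fractal set span a generic affine subspace.
\end{abstract}

\maketitle

\section{Introduction}

For a compact set $E\subset\R^d$ and $1\le k\le d$, the congruence classes of $k$-simplices with vertices in $E$ are described by the set
$$T_k(E)=\big\{(|x_i-x_l|)_{0\le i<l\le k}:\ x_0,\dots,x_k\in E\big\}\subset\R^{\binom{k+1}2}.$$
The Falconer problem for simplices asks for $\alpha_{k,d}$, the infimum of those $\alpha$ for which $\dim_{\mathcal H}(E)>\alpha$ forces $T_k(E)$ to have positive Lebesgue measure. The case $k=1$ is the distance problem of Falconer \cite{Fal}. His conjecture $\alpha_{1,d}=d/2$ was recently settled in \cite{OAI}, see also \cite{Ina}; we do not use this result.

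For $k\ge2$, Grafakos, Greenleaf, Iosevich and Palsson \cite{GGIP} approached the problem through multilinear generalized Radon transforms. They gave the threshold $d-\frac{d-1}{2k}$ and expected that it could be lowered. Erdo\u{g}an, Hart and Iosevich \cite{EHI} obtained $\frac{d+k+1}2$, which was improved to $\frac{d+k}2$ in \cite{IPPS}. Using the action of the rigid motions, Greenleaf, Iosevich, Liu and Palsson \cite{GILP} proved
$$\max\Big\{k-1,\frac d2\Big\}\le\alpha_{k,d}\le\frac{dk+1}{k+1}.$$
Pham, Shen and Xue \cite{PSX} recently reached the threshold $d-1$ for $k=d-1$, by working with the affine spans of the vertices.

When $k<d$, none of these upper bounds is smaller than $k$, and this value is a natural barrier. If all vertices but one are frozen, the last vertex is described by $k$ distances, and a set of dimension less than $k$ cannot fill out a positive measure subset of $\R^k$. We show that, for simplices of large dimension, the threshold is nevertheless within $O(1/k)$ of $k-1$.

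\begin{theorem}\label{main}
Let $\frac{3d+5}4\le k\le d$, and put $p=\max\{1,\lfloor\frac{2k-d-5}{24}\rfloor\}$. If $E\subset\R^d$ is compact and
$$\dim_{\mathcal H}(E)>k-1+\frac1p,$$
then $\mathcal L^{\binom{k+1}2}(T_k(E))>0$. Moreover,
\begin{equation}\label{twosided}
k-1+\frac1k\le\alpha_{k,d}\le k-1+\frac{112}k.
\end{equation}
\end{theorem}

\begin{remark}
The exponent in Theorem \ref{main} is below $k$ as soon as $2k-d\ge53$. For instance, it gives $799<\alpha_{800,1000}\le799+\frac1{24}$, where the best earlier upper bound was $900$. For $k=d$ the bound of \cite{GILP} has a better constant, so the new cases are those with $k<d$. We do not determine the constant in front of $1/k$, and we do not treat smaller $k$.
\end{remark}

\begin{remark}
It follows that the threshold for \emph{similarity} classes of $k$-simplices lies between $k-1$ and $k-1+\frac{112}k$ in the same range. The upper bound for it in \cite{GILP} is $\frac{dk}{k+1}$, which is at least $k$ when $k<d$.
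\end{remark}

\subsection{A multilinear projection theorem}
Throughout, $c=d-k$ and $D=d+1$. For $y\in\R^d$ put
$$\ty=(y,|y|^2)\in\R^D,\qquad y^*=(-2y,1)\in\R^D,$$
so that $|x-y|^2=\la x^*,\ty\ra+|x|^2$. The distances from $y$ to frozen vertices $x_1,\dots,x_j$ therefore carry the same information as the orthogonal projection $\pi_U\ty$ onto $U=\operatorname{span}(x_1^*,\dots,x_j^*)$. If $n$ vertices are left free, we are led to the map
$$\Phi_U(y_1,\dots,y_n)=\Big((\pi_U\ty_i)_{i},\ (|y_i-y_l|^2)_{i<l}\Big)\in U^n\times\R^{\binom n2}.$$
Integration over its fibers is a multilinear generalized Radon transform. We call a probability measure $\mu$ on the unit ball \emph{$s$-Frostman} if $\mu(B(x,r))\lesssim r^s$ for all $x$ and $r$.

\begin{theorem}\label{proj}
Let $p\ge2$ be an integer, and let $k\le d$ satisfy $2k-d\ge24p+5$. Put
$$a=\frac1p,\qquad s=k-1+a,\qquad n=6p,\qquad j=k+1-n.$$
If $\mu$ is $s$-Frostman on $\R^d$, then $(\Phi_U)_*\mu^n$ is absolutely continuous for almost every $j$-dimensional subspace $U\subset\R^D$.
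\end{theorem}

The idea is that freezing $k$ vertices leaves a deficit of $1-a$ dimensions, and each further free vertex recovers a fixed multiple of $a$. The main difficulty comes from the $\binom n2$ edges between the free vertices, which couple them nonlinearly.

Several ingredients have well-known ancestors. Averaging over $U$ follows the Fourier proof of Marstrand's theorem \cite{Mat}, and Lemma \ref{step} is a Gaussian form of the $L^2$ argument in \cite{Fal}. Generic linear combinations are used to raise dimension, as in \cite{EM}. The separation of heavy plates is in the spirit of \cite{Orp,GIOW,DORZ}. Slicing, and the passage to a measure that charges no hyperplane, appear in the work \cite{SY,GP} on volumes of simplices. The gluing argument in Proposition \ref{generic} is modelled on the one of Raz and Safra \cite{RS}.

We write $X\lesssim Y$ if $X\le CY$, where the constant may depend on $d$, on the Frostman constant and on the small parameters in exponents. We write $X\approx Y$ for a two-sided bound, also for positive definite matrices. A constant $C$ that appears in an exponent depends only on $d$. Put $F(\zeta)=\int e^{i\la\zeta,\ty\ra}d\mu(y)$. The Frostman condition gives
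\begin{equation}\label{ball}
\int_{B(x,L)}|F|^2\lesssim L^{D-s}\qquad(x\in\R^D,\ L\ge1),
\end{equation}
and the same holds if $\mu$ is replaced by a measure $\mu_0\le\mu$. If $f$ is the Fourier transform of a measure supported in a fixed ball, then, for $r=1,2$ and every $M$,
\begin{equation}\label{lc}
|f(x)|^r\lesssim\int|f(x')|^r(1+|x-x'|)^{-M}dx'.
\end{equation}

In Sec.~\ref{secsimplex} we deduce the positive measure statement of Theorem \ref{main} from Theorem \ref{proj}. Sec.~\ref{secdil} contains the gain produced by many free vertices, and Sec.~\ref{secedge} deals with the edges between them. Theorem \ref{proj} is proved in Sec.~\ref{secproof}, and the lower bound in \eqref{twosided} in Sec.~\ref{secsharp}.

\section{Application to the distribution of simplices}\label{secsimplex}

\subsection{Flats spanned by points of a fractal set}
To apply Theorem \ref{proj}, we need frozen vertices whose span is generic.

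\begin{proposition}\label{generic}
Let $\mu$ be $s$-Frostman with $s>d-c-1$, and suppose that $\mu$ gives zero mass to every hyperplane. Let $m_0=2c+2<d$. Then there is a nonzero measure $\varpi\lesssim\mu^{m_0+1}$, carried by affinely independent tuples, under which the affine span of the tuple has an absolutely continuous distribution on the space of $m_0$-flats.
\end{proposition}

\begin{proof}
We recall the basic facts on slices \cite[Chaps.~9, 10]{Mat}. Let $m\ge c+1$. For almost every $m$-dimensional subspace $L$, the projection of $\mu$ to $L^\perp$ is absolutely continuous, and so $\mu=\int_{L^\perp}\mu_{L+z}\,dz$, with $\mu_V$ carried by $V$. Almost every slice has finite $t$-energy for $t<s-(d-m)$, so it charges no flat of dimension less than $m-c$. By uniqueness of disintegration, slices of slices are slices.

The main point is to show that
\begin{equation}\label{irred}
\text{for almost every $m_0$-flat $V$, the slice $\mu_V$ charges no proper subflat of $V$.}
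\end{equation}

Any finite measure $\nu$ is a countable sum of mutually singular pieces, each carried by a flat and vanishing on its proper subflats. For $\nu$-almost every $x$, let $G(\nu,x)$ be the flat of the piece to which $x$ belongs. For any fixed flat $G'$ we have $G(\nu,x)\subset G'$ for $\nu$-almost every $x\in G'$.

Choose $x$ according to $\mu$, and then a uniformly random flag $V_{c+1}\subset\dots\subset V_d$ through $x$. Write $G(V)=G(\mu_V,x)$. Given $V_m$, there are only countably many possibilities for $G(V_m)$, so almost surely $G(V_{m-1})\subset G(V_m)\cap V_{m-1}$. The right side has dimension $\dim G(V_m)-1$. Say that step $m$ is \emph{regular} if equality holds in this inclusion. The defect $m-\dim G(V_m)$ vanishes for $m=d$ and never exceeds $c$. As $m$ decreases, it stays constant at regular steps and increases at the others.

We claim that, for $m\ge c+3$, almost surely step $m+1$ is regular whenever step $m$ is. This implies \eqref{irred}. Indeed, if the defect at level $m_0$ is positive, then some step above $m_0$ is irregular. Hence so are the $c+1$ steps $c+3,\dots,m_0+1$, and the defect at level $c+2$ exceeds $c$.

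Suppose that the claim fails, and write $V=V_{m+1}$. Then there is an $r\ge m-c\ge3$ such that, with positive probability, the pair $(Z,W)=(V_{m-1},V_m)$ satisfies
\begin{equation}\label{flag}
\dim G(W)=r\le\dim G(V)-2,\qquad G(Z)=G(W)\cap Z.
\end{equation}
Let $W_1,W_2,W_3$ be independent uniform hyperplanes of $V$ through $x$. Given $W_1\cap W_3$, the law of $(W_1,W_3)$ is equivalent to a product measure on the pencil. Two applications of the Cauchy--Schwarz inequality now show that, with positive probability, \eqref{flag} holds for all four pairs $(W_i\cap W_3,W_i)$ and $(W_i\cap W_3,W_3)$, $i=1,2$.

On this event, with $G_i=G(W_i)$, we have $G_i\cap W_3=G_3\cap W_i$ for $i=1,2$. These are two hyperplanes of $G_3$, and they are almost surely distinct. So they span $G_3$, and they meet in dimension $r-2\ge1$. Since $W_3$ is independent of $G_1\cap G_2$, it follows that $\dim(G_1\cap G_2)\ge r-1$. Thus $G_3$ lies in the flat $G'$ spanned by $G_1$ and $G_2$, and $G'$ is a proper subflat of $G(V)$, because $\dim G'\le r+1$.

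Let $\nu$ be the piece of $\mu_V$ to which $x$ belongs. Then $\nu(G')=0$. Given $V,W_1,W_2$, there are countably many possibilities for $(\nu,G')$, and the law of $W_3$ is absolutely continuous on the hyperplanes of $V$, since $m-2\ge c+1$. By Fubini's theorem, the slice $\nu_{W_3}$ almost surely gives zero mass to $G'$. But it almost surely charges $G_3$, since $x$ is a typical point of $\nu_{W_3}$ and $G_3$ is one of countably many flats determined by $W_3$. This contradiction proves the claim.

Finally, put
$$\varpi=\int\operatorname{vol}(x_0,\dots,x_{m_0})^{d-m_0}\,\mu_V^{m_0+1}\,dV,$$
where $\operatorname{vol}$ is the volume of the simplex. By \eqref{irred}, $\varpi\ne0$. Apply the affine Blaschke--Petkantschin formula \cite[Thm.~7.2.7]{SW} to a mollification of $\mu$. By the Lebesgue differentiation theorem, the restrictions of the mollifications to $V$ converge weakly to $\mu_V$ for almost every $V$. Fatou's lemma then gives $\varpi\lesssim\mu^{m_0+1}$.
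\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{main}}
After scaling, $E$ carries an $s$-Frostman measure $\mu$, where $s=k-1+1/p$ if $p\ge2$, and $s>k$ if $p=1$. If $\mu$ charges a hyperplane, we restrict to it, normalize, and lower $d$. This preserves the inequality $k\ge3c+5$, which is our hypothesis, and increases $2k-d$. Since $s>k-1$, we still have $d\ge k$. We may thus assume that Proposition \ref{generic} applies.

Choose the first $2c+3$ vertices according to $\varpi$, and the others independently according to $\mu$. We show that the vector of squared distances has an absolutely continuous distribution, by adding vertices and using Fubini's theorem.

First let $i\le2c+2$. The Fourier transform of the law of $(|x_l-y|^2)_{l\le i}$, with $y$ distributed by $\mu$, has modulus $|F(\sum\lambda_lx_l^*)|$. If $|\lambda|\approx R$, then some $|\lambda_l|\approx R$. By \eqref{lc}, the Frostman condition and \eqref{ball},
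$$\int|F(z+\lambda_lx^*)|^2d\mu(x)\lesssim R^{-s}R^{D-s}$$
uniformly in $z$. Since $i+D\le k+3c+3<2s$, this law is in $L^2$ for $\mu^i$-almost every $(x_1,\dots,x_i)$. Hence the distances among the first $2c+3$ vertices have an absolutely continuous law under $\mu^{2c+3}$, and so also under $\varpi$.

Next suppose that $i\ge2c+3$ vertices have been chosen, and that $U_i=\operatorname{span}(x_1^*,\dots,x_i^*)$ has an absolutely continuous law. This is true for $i=2c+3$. If $i<s$, Marstrand's theorem in $\R^D$ shows that, almost surely, the distances from a new vertex to $x_1,\dots,x_i$ have an absolutely continuous conditional law. The law of $U_{i+1}$ is again absolutely continuous. Indeed, it suffices to check this for uniform $U_i$. Then the new span is a uniform $i$-flat through a $\mu$-random point, and the projections of $\mu$ along almost every $i$-dimensional subspace are absolutely continuous.

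If $p=1$, we continue up to $i=k$ and are done. If $p\ge2$, we stop at $j=k+1-n$ vertices. This is allowed, since $k-2c\ge\frac{k-c}2\ge12p$ gives $j\ge2c+3$. Theorem \ref{proj} with $U=U_j$ then takes care of all the remaining distances. As our measure is nonzero and carried by $E^{k+1}$, the set $T_k(E)$ has positive measure.

Finally, $1/p\le112/k$. This is trivial for $k\le112$, and otherwise it follows from $p\ge\frac{2k-d-28}{24}\ge\frac{2k-79}{72}$. \qed

\section{Gaussian averages and sums of dilates}\label{secdil}

In Secs.~\ref{secdil}--\ref{secproof} we use the notation of Theorem \ref{proj}, and we put $N=2p$, so that $N\ge4$ and $aN=2$. The letters $g,g_1,g_2,\dots$ denote independent standard Gaussian vectors in $\R^D$. For two points $y,y'$ we write $\Delta=\ty-\ty'$.

Let $I\subset\{1,\dots,n\}$, and let $\Sigma$ be a positive definite matrix indexed by $I$. Let $\eta=(\eta_i)_{i\in I}$ be a centered Gaussian family in $\R^D$ with covariance $\Sigma\otimes\mathrm{Id}$. Define
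\begin{equation}\label{defN}
\cN(\Sigma)=(\det\Sigma)^{s/2}\,\E\prod_{i\in I}|F(\eta_i)|^2
=(\det\Sigma)^{s/2}\int e^{-\frac12\sum\Sigma_{il}\la\Delta_i,\Delta_l\ra}\,d\mu^{2|I|}.
\end{equation}
The last integral decreases as $\Sigma$ increases, while the Gaussian density with covariance $\Sigma/C$ is dominated by a multiple of the one with covariance $\Sigma$. Hence $\cN(\Sigma)\approx\cN(\Sigma')$ whenever $\Sigma\approx\Sigma'$. The Frostman condition gives
\begin{equation}\label{triv}
\E|F(x+\kappa g)|^2\lesssim\kappa^{-s}\qquad(x\in\R^D,\ \kappa>0),
\end{equation}
and so $\cN\lesssim1$. Our aim is to improve on this bound on average.

Fix an even $\psi_0\in C_0^\infty(\R^D)$ with $\psi_0,\widehat{\psi_0}\ge0$ and $\psi_0\ge1$ on $B(0,4)$. Then $\psi(w)=e^{-|w|^2/2}\psi_0(w)$ satisfies $\widehat\psi(\zeta)\gtrsim e^{-|\zeta|^2/2}$. Put
$$q_\kappa(\zeta)=\kappa^s\iint e^{-\la\zeta,\Delta\ra^2/2}\,\psi(\kappa\Delta)\,d\mu(y)d\mu(y')\qquad(\kappa\ge1),$$
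and $q_\kappa=q_1$ for $\kappa<1$. Then $q_\kappa\lesssim1$. Dominating Lebesgue measure on $[-1,1]$ by a Gaussian and expanding the square, we get
\begin{equation}\label{line}
\int_{-1}^1\E|F(x+t\zeta+\kappa g)|^2\,dt\lesssim\kappa^{-s}q_\kappa(\zeta)\qquad(x,\zeta\in\R^D,\ \kappa>0).
\end{equation}

\begin{lemma}\label{dilates}
Let $F_0$ be defined like $F$, from a measure $\mu_0\le\mu$. For $\rho,\kappa\ge1$, $x\in\R^D$ and $\e>0$,
$$\int_{|\zeta|\le\rho}|F_0(x+\zeta)|^2\,q_\kappa(\zeta)^N\,d\zeta\lesssim\rho^{c+\e}\kappa^N.$$
\end{lemma}

Without the factor $q_\kappa^N$, the bound \eqref{ball} would give $\rho^{c+2-a}$.

\begin{proof}
Let $\nu$ be the law of $w=\kappa\Delta$ under $\mu\times\mu$, multiplied by $\kappa^s\psi(w)$. It is supported in a fixed ball, $\nu(B(w,r))\lesssim r^s$, and $\widehat\nu\ge0$. Let $m$ be the image of $d\lambda\,d\nu(w)$, $1\le\lambda\le2$, under $(\lambda,w)\mapsto\lambda w$, and put
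$$h(\zeta)=\widehat m(\zeta)=\int_1^2\widehat\nu(\lambda\zeta)\,d\lambda\ge0.$$
Since $q_\kappa(\kappa\zeta)$ is a Gaussian average of $\widehat\nu(\lambda\zeta)$ over $\lambda\in\R$,
\begin{equation}\label{qh}
q_\kappa(\zeta)\lesssim\sum_{t\in2^{\mathbb Z}}te^{-t^2/2}\,h(t\zeta/\kappa).
\end{equation}

\emph{Step 1: the curvature of the paraboloid gains one dimension.} We claim that
\begin{equation}\label{cone}
(m\times m)\{|z-z'|\le r\}\lesssim\kappa r^{s+1}\qquad(0<r\le1).
\end{equation}
Write $z=\lambda w$ and $z'=\lambda'w'$. The part with $|w|\le4r$ contributes $O(r^{2s})$. For $|w|>4r$, the point $w'$ must be within $r$ of the segment from $w/2$ to $2w$, and the admissible $\lambda$ form a set of length $O(r/|w|)$.

To bound the $\nu$-measure of this neighborhood of the segment, fix $y'$. The unit vector $v=w/|w|=(v',v_D)$ is the direction of a chord of the bounded paraboloid, so $|v'|\gtrsim1$. Along the line $\ty'+tv$, the defining function of the paraboloid equals $|v'|^2t(t_0-t)$ for some $t_0$. If a point of this line with $t\approx|w|/\kappa$ is within $r/\kappa$ of the paraboloid, then $|t-t_0|\lesssim r/|w|$. So the admissible $\ty$ lie in $O(\kappa/|w|)$ balls of radius $r/\kappa$, and the $\nu$-measure in question is $O(\kappa r^s/|w|)$. Since $\int|w|^{-2}d\nu\lesssim1$, we obtain \eqref{cone}.

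\emph{Step 2: a sum of $N$ copies of $m$ has dimension $k+1$.} By \eqref{cone}, $\int_{|\zeta|\le\rho}h^2\lesssim\kappa\rho^{D-s-1}$. Averaging over subspaces, we find a $(k+1)$-dimensional subspace $H$ such that
$$\int_{\zeta\in H,\ |\zeta|\approx\rho}h^2\lesssim\kappa\rho^{1-a+\e}\qquad\text{for all }\rho\ge1.$$
From the definition of $h$ and the positivity of $\widehat\nu$, we have $h(\zeta)\lesssim\int_{1/2}^2h(\lambda\zeta)d\lambda$. Together with \eqref{lc} on $H$, this gives $h(\zeta)^2\lesssim\kappa\rho^{-a+\e}$ for $\zeta\in H$, $|\zeta|\approx\rho$. As $aN=2$, we conclude, after renaming $\e$, that $\int_{H\cap B(0,\rho)}h^N\lesssim\kappa^{N/2}\rho^\e$. The measure $m^{*N}$ and its Fourier transform $h^N$ are both nonnegative, so
\begin{equation}\label{hN}
\int_{|\zeta|\le\rho}h^N\lesssim\rho^Dm^{*N}\big(B(0,\tfrac C\rho)\big)\le\rho^D\big((\pi_H)_*m^{*N}\big)\big(B(0,\tfrac C\rho)\big)\lesssim\kappa^{N/2}\rho^{c+\e}.
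\end{equation}

\emph{Step 3: summation.} For every $L>0$,
$$\int_{|\zeta|\le\rho}|F_0(x+\zeta)|^2h(\zeta/L)^Nd\zeta\lesssim\kappa^{N/2}\rho^{c+\e}(1+L)^2.$$
For $L\le1$, use $|F_0|\le1$ and \eqref{hN}. For $L\ge\rho$, use \eqref{ball} and $D-s=c+2-a$. For $1<L<\rho$, split the integral into cubes of side $L$. On each cube use \eqref{ball}, and sum the suprema of $h(\cdot/L)^N$ by \eqref{lc} and \eqref{hN}. This gives $L^{D-s}\kappa^{N/2}(\rho/L)^{c+\e}$, as required.

By \eqref{qh} and Minkowski's inequality, the integral in the lemma is $O(\rho^{c+\e}\kappa^{N/2+2})$, and $N/2+2\le N$.
\end{proof}

Summing over dyadic shells and using H\"older's inequality, we obtain, for any $\rho>0$ and any $N$ positive numbers $\kappa_b$,
\begin{equation}\label{gaussdil}
\rho^s\,\E\Big[|F(x+\rho g)|^2\prod_bq_{\kappa_b}(\rho g)\Big]\lesssim\rho^{a-2+\e}\prod_b(1+\kappa_b).
\end{equation}
For $\rho<1$ this is trivial. In what follows, $\Sigma_I$ denotes a principal submatrix, and $dQ$ is Haar measure on $O(n)$.

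\begin{lemma}\label{boost}
Let $M$ be a positive definite $n\times n$ matrix with eigenvalues $\tau_1^2\ge\dots\ge\tau_n^2\ge1$, and let $|I|=5p$. Then
$$\int\cN\big((QMQ^T)_I\big)\,dQ\lesssim(\tau_1\tau_2)^{a-2+\e}\prod_{l\ge3}\tau_l.$$
\end{lemma}

\begin{proof}
We may assume that $M=\tau^2$, where $\tau=\operatorname{diag}(\tau_l)$. If $X$ is upper triangular and close to the identity, then so is $\tau^{-1}X\tau$, and hence $X\tau^2X^T\approx\tau^2$. By the QR decomposition, it therefore suffices to bound $\int\cN(\Gamma\tau^2\Gamma^T)\,d\Gamma$ over a bounded set of $5p\times n$ matrices $\Gamma$.

Orthogonalize the rows of $\Gamma\tau$, always choosing next the row farthest from the span of its predecessors. After splitting the domain into finitely many parts, we may assume that this is the natural order. Then we can write
$$\eta_b=\sum_{i<b}\lambda_{bi}\kappa_ig_i+\kappa_bg_b,\qquad|\lambda_{bi}|\le1,$$
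where $\kappa_b$ is comparable to the $b$-th singular value of $\Gamma\tau$. In particular
\begin{equation}\label{kappa}
\kappa_b\lesssim\tau_b,\qquad\kappa_1\kappa_2\gtrsim\tau_1\tau_2\,|\Gamma^1\wedge\Gamma^2|,
\end{equation}
where $\Gamma^1,\Gamma^2$ are the first two columns of $\Gamma$.

Since $5p\ge2N+2$, we can choose disjoint sets $I_1,I_2\subset\{3,\dots,5p\}$ with $N$ elements each. For $b\in I_i$, replace $\lambda_{bi}$ by $\lambda_{bi}+t_b$, where $|t_b|\le1$. This adds to row $b$ of $\Gamma$ a bounded combination of the first two rows, with coefficients depending only on those rows. It preserves $d\Gamma$ and the $\kappa_b$, and it changes the singular values by bounded factors. We may thus average over the $t_b$, at the cost of passing to a larger bounded domain on which \eqref{kappa} still holds.

Now integrate in $g_b$ and $t_b$ for $b=5p,\dots,3$, in this order, using \eqref{line} if $b\in I_1\cup I_2$ and \eqref{triv} otherwise. The average of $\cN$ is at most a constant times
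$$(\kappa_1\kappa_2)^s\,\E\Big[|F(\kappa_1g_1)|^2\prod_{b\in I_1}q_{\kappa_b}(\kappa_1g_1)\cdot|F(\lambda_{21}\kappa_1g_1+\kappa_2g_2)|^2\prod_{b\in I_2}q_{\kappa_b}(\kappa_2g_2)\Big].$$
By \eqref{gaussdil}, applied first in $g_2$ and then in $g_1$, this is $\lesssim(\kappa_1\kappa_2)^{a-2+\e}\prod_{b\ge3}(1+\kappa_b)$. The lemma follows from \eqref{kappa}, because $|\Gamma^1\wedge\Gamma^2|^{-2}$ is locally integrable for columns of length at least $4$.
\end{proof}

\section{The edges between the free vertices}\label{secedge}

Fix measures $\mu_1,\dots,\mu_n\le\mu$. Let $\omega$ be a symmetric $n\times n$ matrix with zero diagonal, and put
$$A_I(\eta,\omega)=\int\exp\Big(i\sum_{l\in I}\la\eta_l,\ty_l\ra+\frac i2\sum_{l,m\in I}\omega_{lm}|y_l-y_m|^2\Big)\prod_{l\in I}d\mu_l(y_l).$$
We write $A$ when $I=\{1,\dots,n\}$. For $\eta\in U^n$, this is the Fourier transform of $(\Phi_U)_*(\mu_1\times\dots\times\mu_n)$. With $\eta$ Gaussian as in \eqref{defN}, let
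$$\cB(\Sigma,\omega)=(\det\Sigma)^{s/2}\,\E|A_I(\eta,\omega)|^2.$$
Expanding the square and taking absolute values shows that $\cB(\Sigma,\omega)\le\cN(\Sigma)$.

To integrate in $\omega$ we need decay, and the relevant size of $\omega$ is
\begin{equation}\label{norm}
\|\omega\|_\Sigma^2=\min_{\Lambda\ \mathrm{diagonal}}\|\Sigma^{-1/2}(\omega_I+\Lambda)\|_{HS}^2=\sum_{l\in I}v_l^T(\Sigma_{I\setminus l})^{-1}v_l,\qquad v_l=(\omega_{ml})_{m\in I\setminus l}.
\end{equation}
The two expressions agree because each entry of $\Lambda$ affects only one column. The minimizing $\Lambda$ depends linearly on $\omega$.

\begin{lemma}\label{step}
Let $l\in I$, $I'=I\setminus l$ and $v=v_l$. Put $\varrho^2=1+v^T(\Sigma_{I'})^{-1}v$ and $\Sigma'=2(\Sigma_{I'}+vv^T)$. Then
$$\cB(\Sigma,\omega)\lesssim\varrho^{D-2s}\,\cB(\Sigma',\omega).$$
\end{lemma}

\begin{proof}
Write $\eta'=(\eta_m)_{m\in I'}$. Then
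$$A_I(\eta,\omega)=\int e^{i\la\eta_l,\ty\ra+i|y|^2\sum v_m}A_{I'}(\eta'+v\otimes y^*,\omega)\,d\mu_l(y).$$
Given $\eta'$, the vector $\eta_l$ is a translate of $\sigma g$, where $\sigma^2=\det\Sigma/\det\Sigma_{I'}$. By Schur's test, the kernel $e^{-\sigma^2|\Delta|^2/2}$ has norm $O(\sigma^{-s})$ on $L^2(\mu)$. Hence
$$\E|A_I|^2\lesssim\sigma^{-s}\int\E|A_{I'}(\eta'+v\otimes y^*,\omega)|^2d\mu(y).$$
Apply $(\Sigma_{I'})^{-1/2}$ and a rotation, so that $\eta'$ becomes standard and $v$ becomes $(\varrho_0,0,\dots,0)$, with $1+\varrho_0^2=\varrho^2$. The first component of $\eta'+v\otimes y^*$ is then $g+\varrho_0y^*$. When $y$ is distributed by $\mu$, its density is $O(\varrho^{-s})$, and it has standard Gaussian tails outside a ball of radius $C\varrho$. So it is at most $C\varrho^{D-s}$ times the centered Gaussian density of variance $2\varrho^2$. Therefore the law of $\eta'+v\otimes y^*$ is at most $C\varrho^{D-s}$ times the Gaussian law with covariance $\Sigma'$. Since $\det\Sigma'\approx\varrho^2\det\Sigma_{I'}$, the lemma follows.
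\end{proof}

A single application of Lemma \ref{step} cannot pay for all $\binom n2$ variables in $\omega$. We apply it $p$ times, and show that each application has to pay for only $O(n)$ of them.

\begin{lemma}\label{edges}
Let $\tau=\operatorname{diag}(\tau_l)$ with $\tau_1\ge\dots\ge\tau_n\ge1$, and let $\Sigma_Q=Q\tau^2Q^T$. For $\varrho\ge1$,
$$\int\int_{1+\|\omega\|_{\Sigma_Q}\ge\varrho}\cB(\Sigma_Q,\omega)\,d\omega\,dQ\lesssim\varrho^{-1}(\tau_1\tau_2)^{a-2+\e}\prod_{l\ge3}\tau_l\cdot\prod_{l=1}^n\tau_l^{\,l}.$$
\end{lemma}

\begin{proof}
Fix $Q$ and $\omega$. Start from $\Sigma_0=\Sigma_Q$ and $I_0=\{1,\dots,n\}$. For $t=1,\dots,p$, apply Lemma \ref{step} with the index $l_t\in I_{t-1}$ that gives the largest term in \eqref{norm}. This produces $I_t$, $\Sigma_t$ and numbers $\varrho_t\approx1+\|\omega\|_{\Sigma_{t-1}}$, with
\begin{equation}\label{iter}
\cB(\Sigma_Q,\omega)\lesssim\cN(\Sigma_p)\prod_{t=1}^p\varrho_t^{D-2s}.
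\end{equation}

We discretize the choices. There are $u_1,\dots,u_p\in\mathbb Z^n$ with $1+|u_t|\approx\varrho_t$ such that
$$\Sigma_t\approx\Sigma_t':=(QM_tQ^T)_{I_t},\qquad M_0=\tau^2,\quad M_t=M_{t-1}^{1/2}(\mathrm{Id}+u_tu_t^T)M_{t-1}^{1/2}.$$
Indeed, at step $t$, take the shortest $u$ for which $QM_{t-1}^{1/2}u$ agrees with $v$ on $I_t$, and round it to a lattice point. The matrices $M_t$ depend only on $\tau$ and $u_1,\dots,u_t$.

For given $Q$ and given data $(l_t,u_t)$, the corresponding $\omega$ satisfy
$$\mathcal Q(\omega):=\sum_{t=1}^p(1+|u_t|)^{-2}\|\omega\|^2_{\Sigma'_{t-1}}\lesssim1.$$
We claim that this ellipsoid has volume
\begin{equation}\label{volume}
\lesssim\prod_{t}(1+|u_t|)^{3n}\prod_l\tau_l^{\,l}.
\end{equation}

Consider first the body $\{\|\omega\|_{\Sigma_Q}\le1\}$. It is the off-diagonal projection of the set of symmetric $S$ with $\|\Sigma_Q^{-1/2}S\|_{HS}\le1$. In the eigenbasis of $\Sigma_Q$, such $S$ satisfy $|S_{lm}|\le\tau_{\max(l,m)}$, so they fill a volume $O(\prod\tau_l^l)$. Adding a diagonal matrix of norm at most $1$ at most doubles the bound on $\|\Sigma_Q^{-1/2}S\|_{HS}$. Hence the projection also has volume $O(\prod\tau_l^l)$.

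Next, for $0\le t<p$, compare the quadratic forms $x^T\Sigma_Q^{-1}x$ and $x^T(\Sigma_t')^{-1}x$ on $\R^{I_t}$, extending $x$ by zero. Their difference has rank at most $2t$, since $\Sigma_t'$ arises from $\Sigma_Q$ by deleting $t$ indices and adding a matrix of rank at most $t$. So they agree on a subspace $X_t$ of codimension at most $2t$. Require that $\omega$ vanish outside $I_t\times I_t$, and that all columns of $\omega_{I_t}+\Lambda$ lie in $X_t$, where $\Lambda$ is the minimizer for $\|\omega\|_{\Sigma'_t}$. These are at most $3nt$ linear conditions, and they imply $\|\omega\|_{\Sigma_Q}\le\|\omega\|_{\Sigma_t'}$. By the min-max principle, all but $3nt$ of the eigenvalues of $\mathcal Q$, relative to $\|\cdot\|^2_{\Sigma_Q}$, are at least $(1+|u_{t+1}|)^{-2}$. Since $\binom n2\le3np$, this proves \eqref{volume}.

The eigenvalues of $M_p$ are at least those of $M_0$, and $\det M_p=\det M_0\prod(1+|u_t|^2)$. So Lemma \ref{boost} gives
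$$\int\cN(\Sigma_p')\,dQ\lesssim(\tau_1\tau_2)^{a-2+\e}\prod_{l\ge3}\tau_l\prod_t(1+|u_t|).$$
In view of \eqref{iter} and \eqref{volume}, it remains to sum $\prod_t(1+|u_t|)^{D-2s+3n+1}$ over $u_t\in\mathbb Z^n$ with $1+|u_1|\gtrsim\varrho$. We have $2s-D>2k-d-3\ge4n+2$, so the sum is $O(\varrho^{-1})$.
\end{proof}

\section{Proof of Theorem \ref{proj}}\label{secproof}

Let $\nu_{U,R}$, for $R=1,2,4,\dots$, be the Littlewood--Paley pieces of $(\Phi_U)_*\mu^n$. It suffices to find $\delta>0$ such that, for large $R$,
\begin{equation}\label{goal}
\int\|\nu_{U,R}\|_{L^1}\,dU\lesssim R^{-\delta}.
\end{equation}
We will split $\mu^n$ into products $\mu_1\times\dots\times\mu_n$ with $\mu_i\le\mu$, and we use the same notation for such a product.

\subsection{Averaging over subspaces}
Regard $\eta$ as an $n\times D$ matrix, and put
$$\Sigma(\eta)=\mathrm{Id}+\eta\eta^T,\qquad w(\eta)=\det\Sigma(\eta)^{-(D-j)/2}.$$
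For any measurable set $\cU$ of subspaces, we claim that
\begin{equation}\label{average}
\Big(\int_\cU\|\nu_{U,R}\|_{L^1}dU\Big)^2\lesssim\iint_\Omega|A(\eta,\omega)|^2w(\eta)\,d\eta\,d\omega+R^{-100}.
\end{equation}
Here $\Omega$ is the set where $|(\eta,\omega)|\approx R$ and $\eta$ is within $R^{1/2}$ of $U^n$ for some $U\in\cU$.

To see this, note that $\nu_{U,R}$ is negligible outside a fixed ball. By Cauchy--Schwarz, Plancherel and \eqref{lc} in $\eta$, we get \eqref{average} with the weight $\int(1+|\eta\pi_{U^\perp}|)^{-M}dU$ in place of $w$. Let $e_1,\dots,e_n$ be right singular vectors of $\eta$, with singular values $\sigma_l$. The vectors $\pi_{U^\perp}e_l$ form an $n\times(D-j)$ corner of a random orthogonal matrix, and such a corner has a bounded density when $j>n$. So the probability that $|\eta\pi_{U^\perp}|\le K$ is $\lesssim K^C\prod(1+\sigma_l)^{-(D-j)}$ for $K\ge1$, and \eqref{average} follows.

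For small $\e>0$, call $(\eta,\omega)$ \emph{$\e$-critical} if the second singular value of $\eta$ and $\|\omega\|_{\Sigma(\eta)}$ are both at most $R^\e$.

\subsection{Noncritical frequencies}

\begin{lemma}\label{noncrit}
The frequencies that are not $\e$-critical contribute $O(R^{-a\e/2})$ to the integral in \eqref{average}.
\end{lemma}

\begin{proof}
Fix dyadic numbers $R\gtrsim\tau_1\ge\dots\ge\tau_n\ge1$, and consider those $\eta$ for which the eigenvalues of $\Sigma(\eta)$ are comparable to $\tau_l^2$. For such $\eta$, the set of $Q$ with $\Sigma_Q\approx\Sigma(\eta)$ has measure $\gtrsim\prod_{l<m}\tau_m/\tau_l$. Indeed, an eigenbasis may be multiplied by $e^Z$, where $Z$ is antisymmetric and $|Z_{lm}|\le\tau_m/\tau_l$ for $l<m$. For these $Q$, the Gaussian density with covariance $\Sigma_Q$ is $\approx\prod\tau_l^{-D}$ at $\eta$. As $j+n=k+1$, our frequencies therefore contribute at most a constant times
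$$\prod_l\tau_l^{\,k+2-2l-s}\iint\cB(\Sigma_Q,\omega)\,d\omega\,dQ.$$
For noncritical frequencies, either $\tau_2\gtrsim R^\e$, or the last integral may be restricted to $\|\omega\|_{\Sigma_Q}\gtrsim R^\e$. By Lemma \ref{edges}, with an arbitrarily small $\e'$, we get the bound
$$\varrho^{-1}\prod_l\tau_l^{3-a-l}\cdot(\tau_1\tau_2)^{a-2+\e'}\prod_{l\ge3}\tau_l\ \lesssim\ R^{2\e'}\varrho^{-1}\tau_2^{-1}\tau_3^{1-a}\ \le\ R^{2\e'}\varrho^{-1}\tau_2^{-a},$$
where $\max(\varrho,\tau_2)\gtrsim R^\e$. There are only $O(\log^nR)$ choices of $\tau$.
\end{proof}

\subsection{Critical frequencies}
Let $R^{-\e}\le\vartheta\le1$. Suppose that each $\mu_l$ is supported within $O(\vartheta)$ of a point $y_l^0$, and that $\cU$ lies within $O(\vartheta)$ of a subspace $U^0$. For $\vartheta=1$ this is no restriction. Let $Z$ be the set of all vectors
\begin{equation}\label{defZ}
\zeta+t\sum_l\theta_l(y_l^0)^*+O\big(\vartheta(|\zeta|+|t|)+R^{2/3}\big),
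\end{equation}
where $\zeta\in U^0$, $R^{1-\e}\lesssim|\zeta|\lesssim R$, $|t|\lesssim R^{1+\e}$ and $\theta\in S^{n-1}$. Let $F_l$ be defined like $F$, from $\mu_l$, and put
$$q^{(l)}(\zeta)=\iint e^{-\la\zeta,\Delta\ra^2/2}d\mu_ld\mu_l\lesssim q_1(\zeta).$$

\begin{lemma}\label{crit}
The $\e$-critical frequencies contribute to the integral in \eqref{average} at most a constant times
\begin{equation}\label{critbound}
R^{-c+C\e}\max_i\,\sup_x\int_Z|F_i(x+\zeta)|^2\prod_{b\ne i}q^{(b)}(\zeta)\,d\zeta+R^{-100}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(\eta,\omega)\in\Omega$ be critical, and let $\theta\in S^{n-1}$ be within $1/R$ of the top left singular vector of $\eta$. Then $\eta=\theta\otimes\zeta+\eta'$ with $|\eta'|\lesssim R^\e$. By \eqref{norm}, $\omega$ is the off-diagonal part of $t\theta\theta^T+S'$, where $t$ is an integer, $|t|\lesssim R^\e(1+|\zeta|)$ and $|S'|\lesssim R^{2\e}$. It follows that $R^{1-\e}\lesssim|\zeta|\lesssim R$ and $w(\eta)\lesssim R^{j-D+C\e}$. Also, $\zeta$ is within $O(\vartheta|\zeta|+R^{1/2})$ of $U^0$.

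The admissible $\theta$ form a set of measure $\approx R^{1-n}$, and there are $O(R^{1+\e})$ values of $t$. Since $(n-1)+1+j-D=-c$, the contribution is at most
\begin{equation}\label{rankone}
CR^{-c+C\e}\int_{S^{n-1}}\sup_{t,\eta',S'}\int|A|^2\,d\zeta\,d\theta,
\end{equation}
with $\zeta$ restricted as above.

Put $W=\sum\theta_l\ty_l=(W',W_D)$. Diagonal entries do not affect the phase of $A$, which therefore equals
$$\la\zeta,W\ra+t\Psi(W)+\mathcal E,\qquad\Psi(W)=W_D\sum\theta_l-|W'|^2.$$
Here $\mathcal E$ is a quadratic polynomial in $(\ty_1,\dots,\ty_n)$ with coefficients $O(R^{2\e})$. Expand $e^{i\mathcal E}$, times a fixed cutoff, in a Fourier series in these variables. Frequencies larger than $R^{3\e}$ are negligible. So, at a cost of $R^{C\e}$, we may replace $\mathcal E$ by $\sum\la x_l,\ty_l\ra$, where $(x_l)$ runs through a fixed set of $O(R^{C\e})$ points.

Let $m$ be the image of $e^{i\sum\la x_l,\ty_l\ra}\prod d\mu_l$ under $W$, so that $\widehat m(\zeta)=\prod F_l(\theta_l\zeta+x_l)$. We have to bound the $L^2$ norm of the Fourier transform of $\chi e^{it\Psi}m$ on our range of $\zeta$, where $\chi$ is a cutoff adapted to a ball of radius $C\vartheta$ that contains the support of $m$. Now $\nabla\Psi(W)=\sum\theta_ly_l^*$. By integration by parts, multiplication by $\chi e^{it\Psi}$ shifts frequencies by
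$$t\sum\theta_l(y_l^0)^*+O(\vartheta|t|+R^{2/3}),$$
up to negligible errors. It is also bounded on $L^2$. So the integral in $\zeta$ is $\lesssim\int_Z|\widehat m|^2$, up to a negligible error, and this bound no longer involves $t,\eta',S'$.

Finally, split the sphere according to the largest coordinate $\theta_i$, and replace $\zeta$ by $\zeta/\theta_i$. This changes only the constants in the definition of $Z$. Integrating in $\lambda_b=\theta_b/\theta_i\in[-1,1]$ and using $\int_{-1}^1|F_b(\lambda\zeta+x_b)|^2d\lambda\lesssim q^{(b)}(\zeta)$, we obtain \eqref{critbound}.
\end{proof}

By Lemma \ref{dilates}, any $N$ of the factors $q^{(b)}$ already make \eqref{critbound} of size $O(R^{C\e})$. Since $n\ge N+2$, it remains to extract a small power of $R$ from one further factor. For this we use
\begin{equation}\label{slab}
q^{(b)}(\zeta)\lesssim\sup_{t\in\R}\mu_b\{y:|\la\zeta,\ty\ra-t|\le1\}.
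\end{equation}

\subsection{Light and heavy parts}
Let $\beta=1/(2k+4)$, and let $\sigma>0$ be small. By a \emph{plate} we mean the set of $y$ for which $\ty$ is within $R^{-\beta}$ of a given $(k+1)$-dimensional affine subspace of $\R^D$. As long as some plate has remaining mass at least $R^{-\sigma}$, remove the part of the measure that lies in it. This gives
$$\mu=\mu^0+\mu^1+\dots+\mu^J,\qquad J\le R^\sigma,$$
where $\mu^1,\dots,\mu^J$ are carried by plates, and $\mu^0$ gives mass less than $R^{-\sigma}$ to every plate. Call $\mu^0$ \emph{light} and $\mu-\mu^0$ \emph{heavy}. Splitting the first three factors of $\mu^n$ gives eight products. Each has two light factors or two heavy factors, and we prove \eqref{goal} for each of them.

\medskip
\noindent\emph{Two heavy factors.} Say that these are the first two. Put $\vartheta=R^{-\e_1}$, with $\e_1\le\e$. Split both heavy factors into their plates, split all $n$ factors into cubes of side $\vartheta$, and split the Grassmannian into cells of diameter $\vartheta$. This produces $O(R^{2\sigma}\vartheta^{-C})$ pieces, each with base points $y_l^0$ and $U^0$.

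For a $(k+1)$-dimensional subspace $H\subset\R^D$, and an orthonormal basis $u_1,\dots,u_j$ of $U$, let
$$\mathcal D_H(U,y_1,\dots,y_n)=|\pi_Hu_1\wedge\dots\wedge\pi_Hu_j\wedge\pi_Hy_1^*\wedge\dots\wedge\pi_Hy_n^*|.$$
There is a $c_0=c_0(d)>0$ such that $\mathcal D_H\le r$ has probability $O(r^{c_0})$ under $dU\,d\mu^n$, uniformly in $H$. Indeed, if $\pi_Hy_l^*$ is within $r$ of the span of its predecessors, then $y_l^*$ is within $r$ of a subspace of dimension at most $n-1+c\le s-1$, and this has probability $O(r)$. Given the $y_l$, the remaining factor in $\mathcal D_H$ is the Jacobian of the projection of $U$ to a fixed $j$-dimensional subspace, whose sublevel sets have polynomially small measure.

Let $H_1,H_2$ be the direction spaces of the two plates of a piece. Call the piece \emph{good} if $\mathcal D_{H_b}\ge\vartheta^{1/2}$ at its base point for $b=1,2$. The other pieces have total mass $O(R^\sigma\vartheta^{c_0/2})$. This also bounds their contribution to \eqref{goal}, because Littlewood--Paley projections are bounded on $L^1$.

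In a good piece, \eqref{defZ} shows that every $\zeta\in Z$ satisfies
$$|\pi_{H_b}\zeta|\gtrsim\vartheta^{1/2}R^{1-\e}\ge R^{1-2\e},\qquad|\zeta|\lesssim R^{1+\e}\qquad(b=1,2).$$
So, in \eqref{slab}, the point $\ty$ lies within $O(r)$ of a $k$-dimensional affine subspace $\Pi$, where $r=R^{-\beta+3\e}$. The defining function $z_D-|z'|^2$ of the paraboloid is concave on $\Pi$. It has second derivative $-2$ in some direction of $\Pi$, since $k\ge2$. Hence the bounded part of $\Pi$ on which it is $O(r)$ has volume $O(r^{1/2})$, and lies between two convex hypersurfaces. This part is therefore covered by $O(r^{-(k-1)/2})$ balls of radius $r^{1/2}$. The Frostman condition now gives $q^{(b)}(\zeta)\lesssim r^{a/2}$ on $Z$, for $b=1,2$.

At least one of these two indices differs from $i$ in \eqref{critbound}. So the critical frequencies contribute $O(R^{C\e-a\beta/2})$. Fix $\e$ so small that this is $O(R^{-a\e/2})$. By Lemma \ref{noncrit} and \eqref{average}, the total contribution to \eqref{goal} is
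$$\lesssim R^{2\sigma+C\e_1-a\e/4}+R^{\sigma-c_0\e_1/2}.$$
This is a negative power of $R$ if we choose first $\e_1$, and then $\sigma$, sufficiently small.

\medskip
\noindent\emph{Two light factors.} We may assume that $\sigma\le1/(4k+12)$. Here we take $\vartheta=1$, and we use a new parameter $\e_0$ in place of $\e$. In \eqref{critbound}, choose a light index $b\ne i$, and let
$$Z_1=\{\zeta:\ |\zeta|\lesssim R^{1+\e_0},\ q^{(b)}(\zeta)\ge R^{-\sigma/2}\}.$$
By Lemma \ref{dilates}, the set $Z\setminus Z_1$ contributes $O(R^{C\e_0-\sigma/2})$.

If $\zeta\in Z_1$, then some slab in \eqref{slab} has $\mu^0$-measure $\gtrsim R^{-\sigma/2}$, which is much more than the measure of any plate. Choose points $z_0,\dots,z_{k+2}$ in this slab successively, each $\tilde z_l$ at distance at least $R^{-\beta}$ from the affine span of its predecessors. The tuples obtained in this way have $(\mu^0)^{k+3}$-measure $\gtrsim R^{-(k+3)\sigma/2}\ge R^{-1/8}$. Conversely, for a fixed tuple with this separation, the set of $|\zeta|\lesssim R^{1+\e_0}$ with $|\la\zeta,\tilde z_l-\tilde z_0\ra|\le2$ for all $l$ has volume
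$$\lesssim R^{\beta(k+2)}R^{(1+\e_0)(c-1)}\le R^{c-1/2+C\e_0}.$$
(If $c=0$ there are no such tuples, and $Z_1$ is empty.) By Fubini's theorem, $|Z_1|\lesssim R^{c-3/8+C\e_0}$. The integrand in \eqref{critbound} is bounded, so the critical frequencies contribute $O\big(R^{C\e_0}(R^{-\sigma/2}+R^{-3/8})\big)$ in total. Choosing $\e_0$ small, and using Lemma \ref{noncrit} and \eqref{average} once more, we obtain \eqref{goal}. This completes the proof of Theorem \ref{proj}. \qed

\section{Sharpness of estimates}\label{secsharp}

It remains to prove that $\alpha_{k,d}\ge k-1+\frac1k$. For $k=2$ this is the value $\frac32$, which was obtained in the plane by a lattice construction in \cite{GILP}. In general a product set suffices.

Let $b\ge2$ and $B$ be integers with $(2b)^k<B$. Let $K$ be the set of numbers in $[0,1]$ whose digits in base $B$ lie in $\{0,\dots,b-1\}$, and put
$$E=[0,1]^{k-1}\times K\subset\R^k\subset\R^d.$$
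Then $\dim_{\mathcal H}(E)=k-1+\frac{\log b}{\log B}$, which can be made arbitrarily close to $k-1+\frac1k$.

For $x_0,\dots,x_k\in E$, the Gram matrix of the vectors $x_i-x_0$ has the form $G+hh^T$. Here $h\in(K-K)^k$, and $G$ is the Gram matrix of $k$ vectors in $\R^{k-1}$. Thus $G$ lies in a bounded part of the boundary of the convex cone of positive semidefinite matrices, whose $r$-neighborhood has measure $O(r)$. For every $l$, the possible vectors $h$ are covered by $(2b)^{kl}$ balls of radius $O(B^{-l})$. So the set of all Gram matrices has measure $O((2b)^{kl}B^{-l})$, which tends to zero as $l\to\infty$. The squared distances are an invertible linear function of the Gram matrix. Hence $T_k(E)$ is a null set, and the proof of Theorem \ref{main} is complete. \qed

\end{document}
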